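\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Local energy decay on Kerr--Newman black holes]
{Local energy decay for gravito-electromagnetic perturbations of Kerr--Newman black holes}
\author{Claude}
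\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the coupled gravitational and electromagnetic perturbations of a charged rotating black hole. On every Kerr--Newman space-time with $Q\neq0$ and $a^2+Q^2<M^2$ we prove uniform energy bounds, with no loss of derivatives, and local energy decay for Chandrasekhar's gauge invariant system. We deduce that the radiative components of both signs of spin decay locally at the rate $t^{-3+\epsilon}$. No smallness or symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the decay of linear perturbations of the Kerr--Newman space-time, the charged and rotating black hole of the Einstein--Maxwell equations. On this background gravitational and electromagnetic waves are coupled. They are governed by a system of four first order equations for gauge invariant quantities, due to Chandrasekhar \cite{Ch}. We show that, for all subextremal parameters, the solutions of this system satisfy a uniform energy bound and a local energy estimate. Neither estimate degenerates at the event horizon, and the second degenerates only on the trapped set.

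For scalar waves on slowly rotating Kerr backgrounds such bounds were obtained by Tataru and Tohaneanu \cite{TT}; see also \cite{DR3,AB}. The range $|a|<M$ was reached in \cite{DRS}. For the Teukolsky equations, which describe perturbations of Kerr itself, we refer to \cite{DHR,Ma} when $a$ is small and to \cite{ST,Mi} when $|a|<M$. This line of work has recently led to proofs of the nonlinear stability of subextremal Kerr \cite{H2,Sz}.

Much less is known in the presence of charge. Giorgi proved linear stability for $a=0$ in \cite{G1}, and boundedness and decay for a gauge invariant system when $|a|,|Q|\ll M$ in \cite{G2}. Giorgi and Wan \cite{GW} treated axisymmetric solutions with $|a|\ll M$, and He \cite{He} proved linear stability for $|a|,|Q|\ll M$. For general parameters mode stability was long supported only by numerics \cite{DGS}. Very recently Hintz \cite{H3} separated the variables in the coupled system and proved mode stability using a transform of Whiting's type \cite{W}. Mode stability by itself gives no bound for the Cauchy problem. To our knowledge, no boundedness or decay theorem for general solutions has been proved outside the slowly rotating regime.

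Our starting point is the idea of \cite{TT}, to use a pseudodifferential multiplier whose commutator is a sum of squares near the trapped set. The main obstacle is that the natural energy of the system is not conserved. Its derivative contains terms of the same order as the energy itself, which are not small and do not vanish on the trapped set. We show in Lemma~\ref{pol} that, on the polarization space of a null covector, the coupling terms cancel and the remaining terms form an exact derivative along the geodesic flow. This allows us to construct a positive energy which decreases in time, up to lower order terms. Superradiance then needs no separate treatment at high frequency, and no reduction to Regge--Wheeler equations is required. The lower order terms are removed using mode stability.

Several other ideas come from earlier work. The weights at infinity are of the $r^p$ type of \cite{DR2}. The red shift \cite{DR1} is used in the microlocal form of \cite{V}. The analysis at the trapped set is related to \cite{WZ,HV,Dy}, and pseudodifferential inner products were used for systems in \cite{H1}. The reduction of local energy decay to a spectral condition is in the spirit of \cite{MST}. We claim no novelty for separability or for mode stability, which are due to \cite{H3}. We include proofs because we need particular versions: unseparated modes of finite regularity in the closed upper half plane, the zero frequency, and solutions concentrated on the horizon.

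Our results concern the gauge invariant components; we do not reconstruct the metric perturbation. The constants depend on $(M,a,Q)$, and no uniformity is claimed in the extremal limit or as $Q\to0$.

Section~2 introduces the equations. Section~3 contains the estimates near infinity and inside the black hole, and Section~4 deals with mode solutions. In Section~5 we describe the trapped rays and prove the main result, Theorem~\ref{main}, followed by the decay estimate in Corollary~\ref{decay}. The components of negative spin are treated, with a loss of derivatives, in Theorem~\ref{neg}.

\section{The perturbation equations in the Kerr--Newman space-time}

Fix $M>0$, $Q>0$ and $a\in\R$ with $a^2+Q^2<M^2$; the sign of $Q$ plays no role. In Boyer--Lindquist coordinates the metric is
\[
-\frac{\Delta}{\rho^2}(dt-a\sin^2\theta\,d\phi)^2+\frac{\rho^2}{\Delta}dr^2+\rho^2d\theta^2+\frac{\sin^2\theta}{\rho^2}\big((r^2+a^2)d\phi-a\,dt\big)^2,
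\]
where
\[
\Delta=r^2-2Mr+a^2+Q^2,\qquad z=r-ia\cos\theta,\qquad \rho^2=z\bar z .
\]
The roots of $\Delta$ are $0<r_-<r_+$. We set $b=ia\sin\theta$ and
\[
Z=(r^2+a^2)\pa_t+a\pa_\phi,\qquad L=Z+\Delta\pa_r,\qquad N=\Delta^{-1}Z-\pa_r,
\]
\[
\cL=\pa_\theta-i\Big(a\sin\theta\,\pa_t+\frac{\pa_\phi}{\sin\theta}\Big)+2\cot\theta,\qquad
\cL'=\pa_\theta+i\Big(a\sin\theta\,\pa_t+\frac{\pa_\phi}{\sin\theta}\Big)-\cot\theta .
\]
The operator $\cL$ maps spin weight $2$ to spin weight $1$, and its formal adjoint is $-\cL'$.

Given a solution of the linearized Einstein--Maxwell equations, align the perturbed Kinnersley tetrad with the principal null directions of the perturbed Maxwell field. The Newman--Penrose scalars $\Psi_0,\Psi_1,\sigma,\kappa$ vanish on the background, so their linearizations are invariant under the remaining changes of tetrad and under diffeomorphisms. Put
\[
u=(u_1,u_2,u_3,u_4)=\big(\sqrt2\,\Delta z\Psi_1,\ \Delta^2\Psi_0,\ 2Q\Delta\bar zz^{-2}\sigma,\ \sqrt2\,Q\Delta^2z^{-2}\kappa\big).
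\]
The components are sections of the line bundles over $\Sp^2$ with spin weights $1,2,2,1$. The powers of $\Delta$ make them regular at the future event horizon. Chandrasekhar's equations (\cite[Chapter 11]{Ch}, \cite[(11)--(14)]{MYZC}) become
\begin{equation}\label{sys}
\begin{split}
(L-\Delta'+3\Delta/z)u_1-(\cL-3b/z)u_2&=(\fm+\fn)u_4,\\
(N+3/z)u_2-(\cL'+3b/z)u_1&=-(\fm-\fn)u_3,\\
(L-\Delta'+3\Delta/z)u_3-(\cL'+3b/z)u_4&=2\bar\fn u_2,\\
(N+3/z)u_4-(\cL-3b/z)u_3&=-4\bar\fn u_1,
\end{split}
\end{equation}
with
\[
\fm=\frac{3M}Q-\frac{3Q}{\bar z},\qquad \fn=\frac{Qz}{\bar z^2}.
\]
We study all solutions of \eqref{sys}, with no constraint on the data.

In the coordinates defined by $dv_+=dt+(r^2+a^2)\Delta^{-1}dr$ and $d\phi_+=d\phi+a\Delta^{-1}dr$ we have $N=-\pa_r$ and $L=\Delta\pa_r+2Z$. Thus \eqref{sys} extends smoothly across $r=r_+$, and
\begin{equation}\label{NL}
[N,L]=\Delta'N-4r\pa_t .
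\end{equation}
For a covector $\xi$ we write
\[
\ell=\xi(L),\quad \nu=\xi(N),\quad \zeta=\xi(Z),\quad \mu=\xi_\theta-i\Big(a\sin\theta\,\xi_t+\frac{\xi_\phi}{\sin\theta}\Big).
\]
The dual metric is $-\rho^{-2}p$, where
\begin{equation}\label{symb}
p=\ell\nu-|\mu|^2,\qquad \Delta\nu+\ell=2\zeta,\qquad \zeta+a\sin\theta\,\Im\mu=\rho^2\xi_t .
\end{equation}

Fix $r_e\in(r_-,r_+)$. For $\tilde t=v_+-\varsigma(r)$ we have
\[
p(d\tilde t)=\varsigma'\big(2(r^2+a^2)-\Delta\varsigma'\big)-a^2\sin^2\theta .
\]
Since $\Delta<r^2+a^2$ for $r>r_-$, this is positive for $\varsigma'=1$. In $r>r_+$ it is also positive for $\varsigma'=(r^2+a^2)/\Delta$, and it is concave in $\varsigma'$. So we can choose $\varsigma$, with $\varsigma'>0$, so that $d\tilde t$ is time-like in $r\ge r_e$ and $\tilde t=t$ for large $r$. We likewise interpolate between $\phi_+$ and $\phi$. From now on $t$ and $\phi$ denote these new coordinates; the vector fields $\pa_t,\pa_\phi$ are unchanged. We work on $[0,\infty)\times\Sigma$, where $\Sigma=\{r\ge r_e\}\subset\R^3$.

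The system \eqref{sys} is symmetric hyperbolic. The coefficient $G^t$ of $\pa_t$ consists of two Hermitian blocks, each with determinant $p(dt)>0$ and a diagonal entry $\varsigma'>0$. The coefficient of $\pa_r$ is $G^r=\operatorname{diag}(\Delta,-1,\Delta,-1)$, which is negative definite for $r_e\le r<r_+$. Hence no boundary condition is needed. Solving for $\pa_tu$ and allowing a source, we write the system as
\begin{equation}\label{ev}
\pa_tu=Hu+f .
\end{equation}
Multiplication by $W(r)\bar u$ and integration by parts give, for $f=0$,
\begin{equation}\label{en}
\frac d{dt}\int_\Sigma WG^tu\cdot\bar u\,drdS=\int_\Sigma\big(W'G^ru\cdot\bar u-2W\mathcal B[u]\big)drdS+\int_{r=r_e}WG^ru\cdot\bar u\,dS .
\end{equation}
Here $dS$ is the measure on the unit sphere and
\begin{equation}\label{B}
\begin{split}
\mathcal B[u]={}&\Big(\frac{3r\Delta}{\rho^2}-\frac32\Delta'\Big)(|u_1|^2+|u_3|^2)+\frac{3r}{\rho^2}(|u_2|^2+|u_4|^2)\\
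&-\frac{6ar\sin\theta}{\rho^2}\Im(u_2\bar u_1+u_3\bar u_4)-\Re\big[(\fm-3\fn)(u_4\bar u_1-u_3\bar u_2)\big].
\end{split}
\end{equation}

We measure $u$ by means of
\[
U=r^{-4}(ru_1,u_2,ru_3,u_4),\qquad \|u\|_{n,\alpha}=\|r^\alpha U\|_{H^n(\Sigma)} .
\]
The Sobolev norms use the Euclidean metric on $\Sigma$ and the standard connections on the line bundles. For large $r$ the components of $U$ are comparable to $\Psi_1$, $\Psi_0$, $r^{-2}\sigma$ and $r^{-2}\kappa$. Written in terms of $U$, the operator $H$ has coefficients bounded with all their derivatives, and it is uniformly elliptic for large $r$. By the standard theory of symmetric hyperbolic systems, \eqref{sys} defines a strongly continuous semigroup on each space $H^{n,\alpha}=\{\|u\|_{n,\alpha}<\infty\}$. Estimates on finite time intervals need only be proved for smooth solutions with bounded support.

\section{Local energy decay near infinity and inside the black hole}

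In these two regions differential multipliers suffice.

\begin{lemma}\label{ends}
Let $0<\alpha<3$, let $n\ge0$ be an integer, and let $R_0$ be large. Suppose that $u$ solves \eqref{ev} on $[0,T]$ and is supported either in $\{r\ge R_0\}$ or in a fixed compact subset of $\{r_e\le r<r_+\}$. Then, uniformly in $T$,
\begin{equation}\label{endsest}
\sup_{[0,T]}\|u\|_{n,\alpha}^2+\int_0^T\|u\|_{n,\alpha-\frac12}^2dt\lesssim\|u(0)\|_{n,\alpha}^2+\int_0^T\|f\|_{n,\alpha+\frac12}^2dt .
\end{equation}
\end{lemma}

\begin{proof}
Consider the first case with $n=0$. We carry out the computation leading to \eqref{en} with $W=r^{2\alpha-6}$, separately for the first two and for the last two equations. Let $U'=(U_1,U_2)$ and $U''=(U_3,U_4)$, and let $e'\approx\|r^\alpha U'\|_{L^2}^2$ and $e''\approx\|r^\alpha U''\|_{L^2}^2$ be the two energies. Since $\fm=O(1)$,
\begin{multline*}
\frac{de'}{dt}+\int r^{2\alpha-1}\big((6-2\alpha)|U_1|^2+2\alpha|U_2|^2\big)dx\\
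\le C\int r^{2\alpha-1}\big(|U'||U''|+r^{-1}|U|^2\big)dx+C\|f\|_{0,\alpha+\frac12}\|u\|_{0,\alpha-\frac12}.
\end{multline*}
The same inequality holds for $e''$, with $U_3,U_4$ on the left. There the term $|U'||U''|$ is absent, because $\fn=O(r^{-1})$. We add a large multiple of the second inequality to the first and then take $R_0$ large. This gives \eqref{endsest} for $n=0$. For general $n$ we apply it to $H^ju$, $j\le n$, and use the ellipticity of $H$.

In the second case we differentiate \eqref{ev} up to $n$ times and use the weight $W=e^{Cr}$. The boundary term in \eqref{en} is nonpositive. For large $C$ the negative term $W'G^r$ dominates $W\mathcal B$ and all the commutators.
\end{proof}

We shall use the following consequence to replace initial data by a source with bounded support.

\begin{lemma}\label{damp}
Let $0<\alpha<3$ and $n\ge0$. There is a smooth function $q(r)\ge0$ with bounded support such that the solutions of $\pa_tu=Hu-qu$ satisfy
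\[
\sup_{t\geq 0}\|u\|_{n,\alpha}^2+\int_0^\infty\|u\|^2_{n,\alpha-\frac12}dt\lesssim\|u(0)\|_{n,\alpha}^2 .
\]
\end{lemma}

\begin{proof}
Let $q$ equal a large constant $q_0$ for $r\le4R_0$. For $j\le n$ let $I_j$ be the left hand side with $j$ in place of $n$, taken over $[0,T]$. Apply the usual $H^j$ energy inequality to $u$ cut off to $r\le4R_0$. This gives
\[
\sup_{[0,T]}\|u\|^2_{H^j(r\le2R_0)}+q_0\int_0^T\|u\|_{H^j(r\le2R_0)}^2dt\lesssim\|u(0)\|_{j,\alpha}^2+\int_0^T\|u\|_{j,\alpha-\frac12}^2dt,
\]
with a constant independent of $q_0$. Next repeat the proof of Lemma~\ref{ends} for $u$ cut off to $r\ge R_0$, with a cutoff equal to $1$ for $r\geq 2R_0$. The damping has a favorable sign and $[H^j,q]$ has order $j-1$. So the part of $I_j$ in $r\ge2R_0$ is at most
\[
C\|u(0)\|_{j,\alpha}^2+C\int_0^T\|u\|_{H^j(r\le2R_0)}^2dt+C_qI_{j-1},\qquad I_{-1}=0 .
\]
For large $q_0$ the two bounds give $I_j\lesssim\|u(0)\|_{j,\alpha}^2+I_{j-1}$, and we conclude by induction.
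\end{proof}

\section{Mode solutions in the Kerr--Newman space-time}

Here we prove mode stability in the form needed later. As explained in the introduction, the separation of variables and the use of a Whiting transform for this system are due to Hintz \cite{H3}. The flux argument for real frequencies goes back to \cite{SR}.

\begin{prop}\label{modes}
Let $\Im\omega\ge0$. If $v\in H^2_{loc}(\Sigma)$, $\|v\|_{0,-\frac12}<\infty$ and $Hv=-i\omega v$, then $v=0$.
\end{prop}

We set
\[
d=M^2-Q^2,\qquad h=\frac{3M}{2Q},\qquad \varrho=r-\frac{Q^2}M,\qquad \gamma_j=-\frac{2Q^{2-j}M^j}{d}\,\pa_t\quad(j=0,1,2),
\]
so that
\begin{equation}\label{gam}
\gamma_2-\gamma_0=-2\pa_t,\qquad\gamma_1^2=\gamma_0\gamma_2,\qquad2h\gamma_0=3\gamma_1,\qquad2h\gamma_1=3\gamma_2 .
\end{equation}
On pairs with spin weights $(1,2)$ we define
\[
\A=\begin{pmatrix}h-ia\gamma_1\cos\theta&\cL+b\gamma_0\\-\cL'+b\gamma_0&-h+ia\gamma_1\cos\theta\end{pmatrix},\qquad
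\begin{aligned}A_1&=\A+h+\gamma_1\varrho,\\ A_2&=\A-h-\gamma_1\varrho .\end{aligned}
\]
The operator $\A$ commutes with $L$, $N$, $\pa_t$, $\pa_\phi$ and functions of $r$.

\begin{lemma}\label{sep}
There is a smooth invertible linear change of unknowns $u\mapsto(F,G)$, depending only on $r$ and $\theta$, which transforms \eqref{sys} into
\begin{equation}\label{FG}
(L-\Delta'-\gamma_0\Delta)F=A_1G,\qquad(\gamma_0-N)G=A_2F .
\end{equation}
Here $F$ and $G$ have spin weights $(1,2)$, and $r|F|+|G|\approx r^4|U|$.
\end{lemma}

\begin{proof}
Let $\bu=(u_1,u_2)$, $\bw=(u_3,u_4)$, $J=\operatorname{diag}(-1,1)$ and
\[
\cD=\begin{pmatrix}\cL'&-N\\L-\Delta'&-\cL\end{pmatrix},\quad
\cD'=\begin{pmatrix}\cL&-N\\L-\Delta'&-\cL'\end{pmatrix},\quad
C=\begin{pmatrix}b&-1\\\Delta&b\end{pmatrix},\quad
C'=\begin{pmatrix}b&1\\-\Delta&b\end{pmatrix}.
\]
Then \eqref{sys} reads
\[
\cD\bu=-\tfrac3zC\bu+(\fm+\fn J)\bw,\qquad\cD'\bw=\tfrac3zC'\bw+\bar\fn(3-J)\bu .
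\]
Multiplying out the matrices we find
\[
CC'=C'C=\Delta_0:=z\bar z-M(z+\bar z)+Q^2,
\]
\[
[\cD,z]=-CJ,\qquad[\cD,\bar z]=JC,\qquad[\cD',z]=-JC',\qquad[\cD',\bar z]=C'J,
\]
\[
\cD C'-C\cD'=2\rho^2\pa_t-3(\bar z-M)+(z-M)J,\qquad
\cD'C-C'\cD=-2\rho^2\pa_t+(\bar z-M)(3-J).
\]
Define
\begin{equation}\label{XY}
X=\Big(M-\frac{Q^2}z\Big)\bu-\frac Q{\bar z}C'\bw,\qquad Y=\Big(M-\frac{Q^2}{\bar z}\Big)\bw-\frac QzC\bu .
\end{equation}
Since $|M-Q^2/z|^2-Q^2\Delta_0/\rho^2=d$, the inverse is
\begin{equation}\label{XYinv}
d\,\bar z\,\bu=(M\bar z-Q^2)X+QC'Y,\qquad d\,z\,\bw=(Mz-Q^2)Y+QCX .
\end{equation}
The identities above give
\begin{align*}
\cD X={}&\big(M-\tfrac{Q^2}z\big)\big(-\tfrac3zC\bu+(\fm+\fn J)\bw\big)-\tfrac{Q^2}{z^2}CJ\bu+\tfrac{Q\Delta_0}{\bar z^2}J\bw\\
&-\tfrac Q{\bar z}\Big(\bar\fn C(3-J)\bu+\big(\tfrac{3\Delta_0}z+2\rho^2\pa_t-3(\bar z-M)+(z-M)J\big)\bw\Big)\\
={}&2hY-2Qz\,\pa_t\bw,\\
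\cD'Y={}&\big(M-\tfrac{Q^2}{\bar z}\big)\big(\tfrac3zC'\bw+\bar\fn(3-J)\bu\big)+\tfrac{Q^2}{\bar z^2}C'J\bw-\tfrac{Q\Delta_0}{z^2}J\bu\\
&-\tfrac Qz\Big(C'(\fm+\fn J)\bw+\big(-\tfrac{3\Delta_0}z-2\rho^2\pa_t+(\bar z-M)(3-J)\big)\bu\Big)\\
={}&2Q\bar z\,\pa_t\bu .
\end{align*}
Substituting \eqref{XYinv} we obtain
\[
(\cD-\gamma_0C)X=\big(2h+\gamma_1(\varrho-ia\cos\theta)\big)Y,\qquad(\cD'+\gamma_0C')Y=-\gamma_1(\varrho+ia\cos\theta)X .
\]
These four equations are \eqref{FG} for $F=(X_1,-Y_1)$ and $G=(Y_2,X_2)$. They arise from \eqref{sys} by multiplication with a matrix of the same form as \eqref{XY}, so the two systems are equivalent. The comparison of norms follows from \eqref{XY} and \eqref{XYinv}.
\end{proof}

Let $D=\Delta^{-1}L$ and $E=\gamma_0\Delta-2Z=\gamma_2(\varrho^2+a^2)-2a\pa_\phi$. In terms of $R_1=\Delta^{-1}F$ and $R_2=\Delta^{-2}G$ the system \eqref{FG} is
\begin{equation}\label{RR}
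(D-\gamma_0)R_1=A_1R_2,\qquad(\Delta D+2\Delta'+E)R_2=A_2R_1 .
\end{equation}

Now let $\pa_t=-i\omega$ and $\pa_\phi=im$. Then $\A=\A_0+a\omega\mathbb B$, where $\A_0$ is selfadjoint and
\[
\mathbb B=\frac1d\begin{pmatrix}2MQ\cos\theta&-(M^2+Q^2)\sin\theta\\-(M^2+Q^2)\sin\theta&-2MQ\cos\theta\end{pmatrix},\qquad\|\mathbb B\|\le\frac{2M^2}d .
\]
An expansion in spin weighted spherical harmonics shows that the eigenvalues of $\A_0$ are $\pm(h^2+(l-1)(l+2))^{1/2}$ for $l\ge\max(2,|m|)$. If $|m|\le1$ there is also the eigenvalue $+h$, which corresponds to $l=1$.

For real $\omega$ the eigenvalues $\lambda$ of $\A$ are real. For $\Im\omega>0$ they satisfy
\begin{equation}\label{lam}
\Im\frac{\lambda^2-h^2+c\lambda}{\omega}\le\frac{4a^2M^4}{d^2}\Im\omega,\qquad0\le c\le Q/M .
\end{equation}
To see this, pair $(\A^2-h^2+c\A)\psi$ with a unit eigenvector $\psi$. We get $\lambda^2-h^2+c\lambda=c_0+c_1\omega+c_2\omega^2$, with $c_1$ real, $c_2=a^2\|\mathbb B\psi\|^2$ and $c_0=\langle(\A_0^2-h^2+c\A_0)\psi,\psi\rangle$. Here $c_0\ge0$, because $c(h^2+j)^{1/2}\le(\frac94+j)^{1/2}\le j$ for $j\ge4$. This proves \eqref{lam}.

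By the \emph{radial system} we mean the ordinary differential system \eqref{RR} with $D=d/dr$ and with $\A$ replaced by an eigenvalue $\lambda$. We write $x=r-r_+$ and
\[
K=(r^2+a^2)\omega-am,\qquad\beta=\frac{2iK(r_+)}{\Delta'(r_+)} .
\]
Thus $E(r_+)=\beta\Delta'(r_+)$, and $\Re\beta\le0$ when $\Im\omega\ge0$.

\begin{lemma}\label{whit}
Let $\omega\ne0$, $\Im\omega\ge0$. Let $(R_1,R_2)$ be a distribution on $\R$, supported in $[r_+,\infty)$, which solves the radial system and is a symbol for large $r$. Suppose that near $x=0$, for some smooth $f$,
\[
R_2=x_+^{-2-\beta}f\quad\text{if }\beta\notin\mathbb Z,\qquad R_2=1_{x>0}f+c_1\delta'+c_2\delta\quad\text{if }\beta\in\mathbb Z .
\]
Then $R_1=R_2=0$.
\end{lemma}

\begin{proof}
The transforms $\hat R_j(y)=\langle R_j,e^{y\varrho}\rangle$ are smooth on the ray $y=2i\omega s$, $s>0$. Put $e=d/M$, so that $\Delta=\varrho^2-2e\varrho+c$ with $e^2-c=(r_+-M)^2$. The first equation gives $\hat R_1=-(y+\gamma_0)^{-1}(\lambda+h+\gamma_1\pa_y)\hat R_2$. By \eqref{gam}, the second then becomes
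\[
(\mathfrak a\hat R_2')'+2\mathfrak b\hat R_2'+\mathfrak c\hat R_2=0,\qquad
\mathfrak a=\frac{y(2i\omega-y)}{y+\gamma_0},\qquad\mathfrak b=ey-\frac{3\mathfrak a}{2y},
\]
\[
\mathfrak c=-cy-2e+\gamma_2a^2-2iam+\frac{\lambda^2-h^2}{y+\gamma_0}+\frac{\gamma_1(\lambda+h)}{(y+\gamma_0)^2}.
\]
Multiplying $\hat R_2$ by $\exp\int\mathfrak b/\mathfrak a$ removes the middle term and replaces $\mathfrak c$ by
\[
\mathfrak c-\mathfrak b'-\frac{\mathfrak b^2}{\mathfrak a}=-cy+\gamma_2a^2-2iam+\frac{\lambda^2-h^2}{y+\gamma_0}+\frac{\gamma_1\lambda}{(y+\gamma_0)^2}-\frac{e^2y^2}{\mathfrak a}-\frac{9\mathfrak a}{4y^2}.
\]
Accordingly, for $s>1$ we define
\[
V(s)=\exp(-2i\omega es)\,(s-1)^{-2i\omega M}s^{-3/2}\hat R_2(2i\omega s).
\]
With $k=Q^2/d$ this function solves
\begin{equation}\label{Veq}
(PV')'+\Big(4\omega^2W-4am\omega-\frac{\lambda^2-h^2+c(s)\lambda}{s+k}-\frac{9P}{4s^2}\Big)V=0,
\end{equation}
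where
\[
P=\frac{s(s-1)}{s+k},\qquad c(s)=\frac{QM}{d(s+k)},\qquad W=(r_+-M)^2s+(1+k)\Big(a^2+\frac{e^2s}{s-1}\Big).
\]

Suppose that $\Im\omega>0$. Then $V$ and $V'$ decay exponentially as $s\to\infty$, because $\varrho-e\ge r_+-M>0$ on the support of $R_2$. Also $PV'\bar V\to0$ as $s\to1$. We multiply \eqref{Veq} by $\bar V/\omega$, integrate, and take the imaginary part. We have $0<c(s)\le Q/M$ and $(s+k)W\ge a^2M^4/d^2$, so \eqref{lam} yields
\[
\frac{\Im\omega}{|\omega|^2}\int_1^\infty P\Big(|V'|^2+\frac{9|V|^2}{4s^2}\Big)ds\le0 .
\]
Hence $V=0$.

Suppose that $\omega$ is real. Then \eqref{Veq} has real coefficients, so $\omega^{-1}P\Im(V'\bar V)$ is constant. The form of $R_2$ near $x=0$ shows that $V$ is $\exp(2i\omega(r_+-M)s)$ times a symbol of order $-\frac12$ at infinity. The constant is therefore nonnegative. Its limit at $s=1$ is $-2M(1+k)^{-1}|\hat R_2(2i\omega)|^2$. It follows that $V=O(s-1)$. The indicial roots of \eqref{Veq} at $s=1$ are $\pm2i\omega M$, so again $V=0$.

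In both cases $\hat R_2$, which is holomorphic in $\Re y<0$, vanishes on a ray in this half plane or on its boundary. So $R_2=0$. Then $R_1'=\gamma_0R_1$, and the support condition gives $R_1=0$.
\end{proof}

In particular, no nonzero solution in the span of $\delta,\delta'$ exists when $\beta\in\{0,-1\}$ and $\omega\neq0$. We make this explicit, evaluating all coefficients at $r_+$. Let $\mathcal P(R_1,R_2)$ be the pair of left hand sides minus right hand sides in the radial system.

If $\beta=-1$ then $\mathcal P(0,\delta)=(-A_1\delta,0)$. If $\beta=0$ then the two components of $\mathcal P(c_0\delta,c_1\delta'+c_2\delta)$ are
\[
(c_0-A_1c_1)\delta'-(\gamma_0c_0+A_1c_2-\gamma_1c_1)\delta,\qquad\big(\Delta'c_2-(2+2\gamma_2\varrho)c_1-A_2c_0\big)\delta .
\]
Up to sign, the determinant of this $3\times3$ system is
\begin{equation}\label{T}
\mathbb T=A_1(A_1A_2+2+2\gamma_2\varrho)+\Delta'(\gamma_0A_1-\gamma_1).
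\end{equation}
We conclude that, at $r=r_+$ and for every eigenvalue $\lambda$,
\begin{equation}\label{nonzero}
A_1\ne0\quad\text{if }\beta=-1,\qquad\mathbb T\ne0\quad\text{if }\beta=0 .
\end{equation}
The second statement also holds for $\omega=0$, where $\mathbb T=(\lambda+h)l(l+1)$.

\begin{proof}[Proof of Proposition~\ref{modes}]
Suppose that $v\ne0$. We may assume that $v$ has a fixed azimuthal number $m$. Apply Lemma~\ref{sep} to $e^{-i\omega t}v$, and remove the factor $e^{-i\omega v_++im\phi_+}$.

Keldysh's theorem \cite[Chapter V]{GK} states that the generalized eigenvectors of a bounded perturbation of a selfadjoint operator with Hilbert--Schmidt resolvent span a dense subspace. Applied to $\A^*$, it shows that some Riesz projection of $\A$ does not annihilate $(F,G)$. Apply this projection, then the highest power of $\A-\lambda$ which gives a nonzero result, and take a component. We obtain a nonzero pair of scalar functions $F,G\in H^2_{loc}$ with
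\begin{equation}\label{ode}
\Delta F'-(2iK+\Delta'+\gamma_0\Delta)F=A_1G,\qquad G'+\gamma_0G=A_2F .
\end{equation}
For real $\omega$ the decay assumption gives
\begin{equation}\label{odedecay}
\int^\infty r^{-7}(r^2|F|^2+|G|^2)\,dr<\infty .
\end{equation}

We claim that $(F,G)$ is analytic at $r_+$. This is a regular singular point of \eqref{ode} with exponents $0$ and $1+\beta$, whose real parts are at most $1$. The solution differs from its first order Taylor polynomial by $O(|x|^{3/2})$, with derivative $O(|x|^{1/2})$. So the polynomial solves the system, written for $x\,d/dx$, up to $O(x^2)$. No exponent is an integer $\ge2$, so the polynomial extends to a convergent power series solution. The difference is a solution of size $O(|x|^{3/2})$, which must vanish on both sides of $r_+$. This proves the claim. It remains to show that $F=G=0$ for $r>r_+$.

\emph{The case $\omega=0$.} Here $\lambda+h\ne0$, and \eqref{ode} gives
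\[
\Delta F''+2iamF'=l(l+1)F,\qquad l\ge1 .
\]
An analytic solution is determined by $F(r_+)$ and $F'(r_+)$, and the equation imposes a nontrivial relation between them. So the analytic solutions form a space of dimension at most one. The operator $\Delta\pa_r^2+2iam\pa_r-l(l+1)$ maps polynomials of degree $\le l+1$ to polynomials of degree $\le l$. Hence there is a nonzero polynomial solution, and its degree is necessarily $l+1\ge2$. By \eqref{odedecay}, $F=0$, and then $G=0$.

\emph{The case $\omega\ne0$.} For $r>r_+$ the pair
\[
(R_1,R_2)=\exp\Big(-2i\int K\Delta^{-1}dr\Big)(\Delta^{-1}F,\Delta^{-2}G)
\]
solves the radial system. The matrix of the system for $(R_1,\varrho R_2)$ is
\[
\begin{pmatrix}\gamma_0&\gamma_1\\-\gamma_1&-\gamma_2\end{pmatrix}
+\frac1\varrho\begin{pmatrix}0&\lambda+h\\\lambda-h-2\gamma_1d/M&-3-2\gamma_2d/M\end{pmatrix}+O(\varrho^{-2}).
\]
The leading matrix has the distinct eigenvalues $0$ and $-2i\omega$. By the theory of irregular singular points \cite[Chapter 5]{CL}, one solution is a symbol of order $-3$, and a second is
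\[
e^{-2i\omega\varrho}\varrho^{-4i\omega M}\big((Q,-M)+O(\varrho^{-1})\big).
\]
The second solution cannot contribute. For real $\omega$ it gives $|G|\approx r^3$, contradicting \eqref{odedecay}, and for $\Im\omega>0$ it makes $v$ grow exponentially. Thus $R_1$ and $R_2$ are symbols at infinity.

Near $r_+$ they are analytic multiples of $x^{-1-\beta}$ and $x^{-2-\beta}$. We extend them to a distribution to which Lemma~\ref{whit} applies. If $\beta\notin\mathbb Z$, we replace the powers of $x$ by powers of $x_+$. If $\beta\le-2$ is an integer, we extend by zero. If $\beta\in\{0,-1\}$, then $R$ is meromorphic and $R(x+i0)-R(x-i0)$ is a solution supported at $r_+$. It vanishes by Lemma~\ref{whit}, so $R$ is analytic and $\mathcal P(1_{x>0}R)=(R_1(r_+)\delta,0)$. By \eqref{nonzero} we can cancel this error by adding multiples of $\delta$ and $\delta'$. In every case Lemma~\ref{whit} gives $R=0$, a contradiction.
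\end{proof}

\section{Local energy decay in the Kerr--Newman space-time}

We begin with the null geodesics. Over $T^*\Sigma\setminus0$ the equation $p=0$ has two distinct real roots $\xi_t=\tau_\pm$. The principal symbol of $H$ is $i(\tau_+\pi_++\tau_-\pi_-)$, where $\pi_\pm$ are complementary projections of rank two, orthogonal with respect to $G^t$. The map $\xi\mapsto-\xi$ exchanges the two halves of the null cone. We describe the half $\xi_t=\tau_+$, on which $\ell,\nu\ge0$ and $H_pt>0$, and identify it with $T^*\Sigma\setminus0$. Here $H_p$ is the Hamilton field of $p$. A dot denotes the derivative $(H_pt)^{-1}H_p$ along the flow.

The quantities $\xi_t$, $\xi_\phi$ and $\cK=|\mu|^2=\ell\nu$ are conserved. By \eqref{NL},
\begin{equation}\label{theta}
\dot\ell=\vartheta\ell,\qquad\dot\nu=-\vartheta\nu,\qquad\vartheta=\frac{\Delta'\nu-4r\xi_t}{H_pt}.
\end{equation}
Put $\eta=\frac12(\Delta\nu-\ell)$, and regard $\zeta=(r^2+a^2)\xi_t+a\xi_\phi$ as a function of $r$. Then
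\[
H_pr=2\eta,\qquad\eta^2=\zeta^2-\Delta\cK,\qquad H_p\eta=\pa_r(\zeta^2-\Delta\cK).
\]
For $r\le r_+$ we have $\eta<0$, except on the invariant set $\cN=\{r=r_+,\ \ell=0\}$. On $\cN$ we have $\xi_t=0$ by \eqref{symb}, and hence $\vartheta>0$. For $r>r_+$ we have $\zeta>0$, and we set $w(r)=\zeta/\sqrt\Delta$. The trapped set is
\[
\Gamma=\{r>r_+,\ \eta=0,\ w'(r)=0\}.
\]

\begin{lemma}\label{flow}
(i) $\Gamma$ lies over a compact subinterval of $(r_+,\infty)$, and $\xi_t>0$, $\ell>0$ on $\Gamma$. Near $\Gamma$ there are smooth functions $\varphi_1,\varphi_2$ and $\varkappa>0$, homogeneous of degree zero, with
\[
\Gamma=\{\varphi_1=\varphi_2=0\},\qquad\dot\varphi_1=\varkappa\varphi_1,\qquad\dot\varphi_2=-\varkappa\varphi_2 .
\]
The bracket $\{\varphi_1,\varphi_2\}$ on $T^*\Sigma$ is nonzero and has a fixed sign on $\Gamma$.

(ii) As $t\to-\infty$, each ray either escapes to $r=\infty$ or accumulates, modulo dilations, at $\Gamma\cup\cN$. A ray through a point near $\Gamma$ with $\varphi_2\ne0$ does not accumulate at $\Gamma$ as $t\to-\infty$.
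\end{lemma}

\begin{proof}
We have $\Delta^{3/2}w'=2r\xi_t\Delta-(r-M)\zeta$. At a zero of $w'$ with $r>r_+$ and $\zeta>0$, it follows that $\xi_t>0$ and
\[
\Delta^{3/2}w''=\frac{2\xi_t}{r-M}\big(r(r-M)^2-M\Delta\big)>0 .
\]
So on the interval $\{r>r_+,\ \zeta>0\}$ the function $w$ has at most one critical point $r_c(\xi_\phi/\xi_t)$, and it is a nondegenerate minimum. On $\Gamma$ we have $\ell=\zeta>0$ and $|\mu|=\zeta/\sqrt\Delta$. Thus \eqref{symb} gives
\[
\Big|\frac{\rho^2(r-M)}{2r\Delta}-1\Big|\le\frac{|a|}{\sqrt\Delta}.
\]
This fails for $r$ near $r_+$ and for large $r$.

Near $\Gamma$ define the smooth functions
\[
X=\xi_t^{-1}\operatorname{sgn}(r-r_c)\big(w(r)^2-w(r_c)^2\big)^{1/2},\qquad Y=\xi_t^{-1}\Delta^{-1/2}\eta .
\]
Since $\pa_rX>0$, we have $\dot X=\varkappa Y$ with $\varkappa>0$. Since $X^2-Y^2=\xi_t^{-2}(\cK-w(r_c)^2)$ is conserved, $\dot Y=\varkappa X$. We take $\varphi_1=X+Y$ and $\varphi_2=X-Y$. On $\Gamma$ we have $\dot X=\dot Y=0$, so there the bracket of $X$ and $Y$ on $T^*\Sigma$ agrees with their space-time bracket. In Boyer--Lindquist coordinates $\eta=-\Delta\xi_r$, and the latter bracket is $\xi_t^{-1}\sqrt\Delta\,\pa_rX>0$. This proves (i).

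If $r$ is not constant along a ray, then the zeros of $\eta$ are simple and lie in $r>r_+$. Two consecutive zeros would force $w$ to have a local maximum. So $r$ is eventually monotone as $t\to-\infty$. If it stays bounded, it is constant on the limit set of the ray, which is invariant. There $\eta=\dot\eta=0$, so the limit set lies in $\Gamma\cup\cN$.

Finally, consider a point near $\Gamma$ with $\varphi_2\ne0$. If its ray accumulates at $\Gamma$, then $\cK=w(r_c)^2$, that is, $\varphi_1\varphi_2=0$. Hence $Y=-X\ne0$. As $t$ decreases, $r$ moves away from $r_c$ and meets no turning point. This proves (ii).
\end{proof}

We can now define the local energy norm. Write $\Gamma_+=\Gamma$ and $\Gamma_-=-\Gamma$. Fix $\chi\in C_0^\infty((r_+,\infty))$ equal to $1$ near the interval in Lemma~\ref{flow}. Choose an $\R^3$-valued symbol $\varphi^+$ of degree zero, supported over a compact subset of $\{r>r_+\}$, which equals $(\varphi_1,\varphi_2,0)$ near $\Gamma$ and has no other zeros over $\operatorname{supp}\chi$. Let $\varphi^-(x,\xi)=\varphi^+(x,-\xi)$.

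All pseudodifferential operators below are classical and properly supported in $\{r>r_e\}$. We call an operator or a symbol \emph{localized} if its kernel or its spatial support is compact. Let $\Phi_\pm$ be localized operators with principal symbols $\varphi^\pm\pi_\pm$, and set
\[
\|u\|_{le}^2=\|(1-\chi)u\|^2_{n,\alpha-\frac12}+\sum_\pm\|\Phi_\pm u\|_{H^n}^2+\|\chi u\|^2_{H^{n-\frac12}},\qquad
\|u\|^2_{LE^{n,\alpha}}=\int_0^\infty\|u(t)\|_{le}^2\,dt .
\]
Like the norm in \cite{TT}, this degenerates only on the trapped set. Indeed, let $B$ be localized and of order zero, with a principal symbol $b$ such that $b\pi_\pm=0$ on $\Gamma_\pm$. Then $\chi b\pi_\pm$ is a combination of the components of $\varphi^\pm\pi_\pm$, so
\begin{equation}\label{leprop}
\|Bu\|_{H^n}\lesssim\|u\|_{le}.
\end{equation}

\begin{theorem}\label{main}
Let $Q\ne0$ and $a^2+Q^2<M^2$. Let $n\ge2$ be an integer and $0<\alpha<3$. Then every solution of \eqref{ev} satisfies
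\begin{equation}\label{mainest}
\sup_{t\ge0}\|u(t)\|_{n,\alpha}+\|u\|_{LE^{n,\alpha}}\lesssim\|u(0)\|_{n,\alpha}+\int_0^\infty\|f(t)\|_{n,\alpha}\,dt .
\end{equation}
The constant depends only on $M,a,Q,n,\alpha$ and the choices made in defining $\Sigma$, $t$ and the norms.
\end{theorem}

We first prove the estimate up to a lower order term, and then remove that term using Proposition~\ref{modes}. The first step rests on the following identity for the form \eqref{B}.

\begin{lemma}\label{pol}
If $u$ is in the range of $\pi_\pm$, then $\mathcal B[u]=-\frac32\vartheta\,G^tu\cdot\bar u$, where $\vartheta$ is evaluated at $\xi_t=\tau_\pm$.
\end{lemma}

\begin{proof}
By continuity we may assume that $\ell\ne0$. The kernel of the principal symbol of \eqref{sys} then consists of the vectors
\[
u=(c\mu,\ c\ell,\ c'\bar\mu,\ c'\ell),\qquad c,c'\in\mathbb C .
\]
For these $u_4\bar u_1=u_3\bar u_2$, so the coupling term in \eqref{B} vanishes. Normalize $|c|^2+|c'|^2=1$. Using $|\mu|^2=\ell\nu$ and \eqref{symb} we get
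\[
\mathcal B[u]=\ell\Big(\frac{3r}{\rho^2}\big(\Delta\nu+\ell+2a\sin\theta\,\Im\mu\big)-\frac32\Delta'\nu\Big)=-\frac32\ell\,(\Delta'\nu-4r\xi_t).
\]
On the other hand,
\[
G^tu\cdot\bar u=\ell\big(\nu\,\pa_{\xi_t}\ell+\ell\,\pa_{\xi_t}\nu-2\Re(\bar\mu\,\pa_{\xi_t}\mu)\big)=\ell\,H_pt .\qedhere
\]
\end{proof}

Thus the energy of a wave packet changes at the rate $3\vartheta$, whatever its polarization. If we weight the energy by a symbol $g$, its derivative is weighted by
\[
\fd g=\dot g+3\vartheta g .
\]
By \eqref{theta}, the symbol $g_0=\xi_t^{2n+3}\ell^{-3}$ satisfies $\fd g_0=0$. It has degree $2n$, and it is smooth and positive near $\Gamma$.

\begin{lemma}\label{escape}
Let $n\ge2$, let $\Lambda$ be large, and let $I\subset(r_e,\infty)$ be a compact interval containing $\operatorname{supp}\chi$. There is a smooth $g\ge0$, homogeneous of degree $2n$ and vanishing near $r=r_e$, such that:

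(i) $\fd g\le0$ everywhere, while $g>0$ on $\{r\in I\}$ and $\fd g<0$ on $\{r\in I\}\setminus\Gamma$;

(ii) $g=g_0\big(1+\Lambda(\varphi_2^2-\varphi_1^2)\big)$ near $\Gamma$;

(iii) $g\lesssim r^{-6}|\xi|^{2n}$ for large $r$.
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. We use three building blocks.

Near $\cN$ let $y=\ell/\nu+(r-r_+)^2$. Then
\[
\dot y=2\vartheta\frac\ell\nu+2(r-r_+)\Big(\Delta-\frac\ell\nu\Big)\frac{\nu}{H_pt}\ge0
\]
for small $y$. Also $\fd\nu^{2n}=(3-2n)\vartheta\nu^{2n}<0$ there. So for small $\epsilon$ the symbol $g_\cN=\nu^{2n}\psi(y/\epsilon)$ satisfies $\fd g_\cN\le0$, with strict inequality on $\cN$.

For large $r$ we have $\zeta=r^2\xi_t(1+O(r^{-1}))$ by \eqref{symb}. Let $k(r)$ be smooth and bounded, zero up to a large radius and with $k'>0$ beyond it. Put
\[
g_\infty=g_0\,k(r)\,\psi\big(\cK/(r\xi_t)^2\big)\,1_{\eta<0}.
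\]
On its support $\eta\approx-r^2\xi_t$ and $\ell=\zeta-\eta\approx r^2\xi_t$. Hence $g_\infty$ is smooth and satisfies (iii). Since $\dot r<0$ there, $\fd g_\infty\le0$. The inequality is strict in the distant past of every ray which comes from infinity.

Near $\Gamma$ put
\[
g_\Gamma=g_0\big(1+\Lambda(\varphi_2^2-\varphi_1^2)\big)\psi(\Lambda\varphi_1^2)\psi(\Lambda\varphi_2^2)\geq 0 .
\]
Then $\fd g_\Gamma<0$ in a punctured neighborhood of $\Gamma$. Moreover $\fd g_\Gamma\le0$ outside the set $S=\{\Lambda\varphi_1^2\le\frac12,\ \frac14\le\Lambda\varphi_2^2\le\frac12\}$, which is compact modulo dilations.

Call a symbol $g\ge0$ of degree $2n$ admissible if it vanishes near $r=r_e$, satisfies $\fd g\le0$ and (iii), and is a constant multiple of $g_\Gamma$ near $\Gamma$. Let $\mathcal O$ be the union of the open sets $\{\fd g<0\}$ over all admissible $g$. We claim that a point outside $\Gamma$, with $r>r_e$, lies in $\mathcal O$ if its backward ray meets $\mathcal O$.

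Suppose the backward ray reaches $\{\fd g<0\}$ after time $T$. Let $b\ge0$ have degree $2n$, be positive at the given point, and have small conic support. With $\Theta_s$ denoting the flow, set
\[
b_s=(b\circ\Theta_s)\exp\Big(3\int_0^s\vartheta\circ\Theta_{s'}\,ds'\Big),\qquad g_1=\int_0^Tb_s\,ds .
\]
The support of $g_1$ is compact modulo dilations and avoids $\Gamma$ and $r=r_e$. Also $\fd g_1=b_T-b$, and $b_T$ is supported in $\{\fd g<0\}$. For large $C$ the symbol $g_1+Cg$ is therefore admissible, with $\fd(g_1+Cg)\le-b$. This proves the claim.

The symbols $g_\cN$ and $g_\infty$ are admissible, so the claim and Lemma~\ref{flow}(ii) give $S\subset\mathcal O$. Hence $g_\Gamma$ becomes admissible after we add a suitable admissible symbol. So $\mathcal O$ contains a punctured neighborhood of $\Gamma$. Using the claim and Lemma~\ref{flow}(ii) again, we see that it contains every point outside $\Gamma$ with $r>r_e$. By compactness, a finite sum of admissible symbols has $\fd g<0$ on $\{r\in I\}\setminus\Gamma$, and after normalization it satisfies (ii). Finally, $g>0$ wherever $\fd g<0$, because $\dot g=0$ at a zero of $g$.
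\end{proof}

\begin{prop}\label{high}
Let $n\ge2$, $0<\alpha<3$ and $R_*>r_e$. There is $R$ such that, if $f$ is supported in $r\le R_*$, the solutions of \eqref{ev} satisfy, uniformly in $T$,
\begin{multline}\label{highest}
\|u(T)\|_{n,\alpha}^2+\int_0^T\|u\|_{le}^2\,dt\lesssim\|u(0)\|_{n,\alpha}^2\\
+\int_0^T\Big(\|u\|^2_{L^2(r\le R)}+\|f\|_{H^n}^2+\|f\|_{H^n}\|u\|_{H^n(r\le R)}\Big)dt .
\end{multline}
\end{prop}

\begin{proof}
We use the inner product $\langle u,u'\rangle=\int G^tu\cdot\bar u'\,drdS$, with norm $\|u\|\approx\|r^3U\|_{L^2}$. Call an expression \emph{negligible} if for some $R$ and every $\epsilon>0$ it is bounded by $\epsilon\|u\|_{le}^2+C_\epsilon\|u\|^2_{L^2(r\le R)}$. The norm $le$ controls $H^{n-\frac12}$ locally. So by interpolation $\|u\|_{le}\|u\|_{H^{n-1}(r\le R)}$ is negligible. We write $\mathrm{Err}$ for a negligible expression plus $O(\|f\|_{H^n}\|u\|_{H^n(r\le R)})$.

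\emph{Step 1. Decoupling.} We construct operators $\Pi_\pm$ with principal symbols $\pi_\pm$ such that $u_\pm=\Pi_\pm u$ solve
\begin{equation}\label{dec}
\pa_tu_\pm=(iT_\pm+S_\pm)u_\pm+\Pi_\pm f+E_\pm u .
\end{equation}
Here $T_\pm$ is symmetric with scalar principal symbol $\tau_\pm$, and $E_\pm$ has order $-1$. The operator $S_\pm$ has order zero, and $S_\pm+S_\pm^*$ has the scalar principal symbol $3\vartheta$. Apart from this last property, the construction is the usual one \cite[Chapter IX]{Ta}.

Let $P$ be a symmetric quantization of $\pi_+$. The operator $C=PH-iT_+P$ has order zero; let $c$ be its principal symbol. Then
\[
CP+PC^*=P(H+H^*)P+i[P^2,T_+].
\]
In a local frame, the principal symbol of the last term is a derivative of $\pi_+$ plus a commutator with $\pi_+$. It vanishes when multiplied by $\pi_+$ on both sides. So \eqref{en} and Lemma~\ref{pol} give $\pi_+(c+c^*)\pi_+=3\vartheta\pi_+$.

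Let $\Pi_+$ be $P$ plus an operator of order $-1$ with symbol $i(\tau_--\tau_+)^{-1}c\pi_-$. Then $\Pi_+H-iT_+\Pi_+$ has principal symbol $c\pi_+=s\pi_+$, where
\[
s=c\pi_+-\pi_+c^*\pi_-+\tfrac32\vartheta\pi_-,\qquad s+s^*=3\vartheta .
\]
We let $S_+$ quantize $s$, which gives \eqref{dec}. The other sign is identical. Below we write the formulas for $u_+$; for $u_-$ all scalar symbols are composed with $\xi\mapsto-\xi$. Note that $\Pi_++\Pi_-$ is the identity up to an operator of order $-1$.

\emph{Step 2. Quadratic forms.} By \eqref{leprop}, the following holds.
\begin{quote}
$(*)$ If $B$ is localized, has order $2n-1$, and its principal symbol vanishes on $\Gamma$, then $\langle Bu_+,u_+\rangle$ is negligible.
\end{quote}
Let $c$ be a real localized scalar symbol of degree $2n$ which vanishes to second order on $\Gamma$. By Taylor's formula $c=\sum b_jb_j'$, where the $b_j,b_j'$ are real, localized, of degree $n$, and vanish on $\Gamma$. Choose quantizations $B_j,B_j'$ and put
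\[
\cQ_c=\sum_j\Re\langle B_ju_+,B_j'u_+\rangle .
\]
These forms have four properties.

(a) \emph{Up to a negligible expression, $\cQ_c$ depends only on $c$.} Suppose that $\sum b_jb_j'=0$. Then $\sum(B_j'^*B_j+B_j^*B_j')$ has order $2n-1$. In its local Weyl symbol the Poisson brackets cancel, and every other term of order $2n-1$ has a factor $b_j$ or $b_j'$. So $(*)$ applies.

(b) \emph{We have $\frac d{dt}\cQ_c=\cQ_{\fd c}+\mathrm{Err}$.} Insert \eqref{dec}. The operators $[B_j,iT_++S_+]$ and $(S_++S_+^*)B_j$ have principal symbols $\dot b_j$ and $3\vartheta b_j$, which vanish on $\Gamma$. The terms containing $E_+u$ are $O(\|u\|_{le}\|u\|_{H^{n-1}(r\le R)})$.

(c) \emph{If $c\ge0$ and $c$ is a sum of squares near $\Gamma$, then $\cQ_c$ is bounded below by a negligible expression.} By (a) and a partition of unity we may assume that $c$ vanishes near $\Gamma$. Write $c=c'b^2$, where $c'\ge0$ has degree zero and $b$ vanishes near $\Gamma$. The sharp G{\aa}rding inequality gives the lower bound $-C\|Bu_+\|^2_{H^{-1/2}}$. This is $O(\|u\|_{le}\|u\|_{H^{n-1}(r\le R)})$.

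(d) \emph{Let $\psi$ be a cutoff of degree zero, supported near $\Gamma$ and equal to $1$ in a neighborhood of it. Let $c_\psi=\psi^2\varkappa g_0(\varphi_1^2+\varphi_2^2)$. Then, with $C_0$ independent of $\psi$,}
\[
\|\chi u_+\|^2_{H^{n-\frac12}}\le C_0\cQ_{c_\psi}+\text{negligible}.
\]
Let $B_j$ quantize $\psi(\varkappa g_0)^{1/2}\varphi_j$. Then $\cQ_{c_\psi}=\sum\|B_ju_+\|^2\ge\langle Bu_+,u_+\rangle$, where $B=\pm i(B_1^*B_2-B_2^*B_1)$. This operator has order $2n-1$. For the right choice of sign, its principal symbol on $\Gamma$ is $\varkappa g_0|\{\varphi_1,\varphi_2\}|$. Choose $C_0$ so that $C_0$ times this exceeds, on $\Gamma$, the symbol of the form $\|\chi\cdot\|^2_{H^{n-1/2}}$. On $\Gamma$ the difference is then the symbol of an operator $B_3^*B_3$, and $(*)$ proves (d).

\emph{Step 3. The multiplier.} Fix a real symbol $b_0$ of degree $n$, supported near $\Gamma$, with $b_0^2=g_0$ in a smaller neighborhood. Let $B_0$ be a localized quantization. Since $\fd(b_0^2)$ vanishes near $\Gamma$, \eqref{dec} gives
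\begin{equation}\label{B0}
\frac d{dt}\|B_0u_+\|^2\le\cQ_{\fd(b_0^2)}+C_1\|\chi u\|^2_{H^{n-\frac12}}+\mathrm{Err}.
\end{equation}
The term with $C_1$ is not negligible. We absorb it by fixing $\Lambda$ much larger than $C_0(1+C_1)$.

Take $R_0$ as in Lemma~\ref{ends}, beyond the supports of $\chi$ and $\varphi^\pm$. Let $I_0=[r_0,2R_0]$ with $r_e<r_0<r_+$. Let $g$ be given by Lemma~\ref{escape} for a slightly larger interval $I$. For $R_1\gg R_0$ put $\tilde g=\chi_0(r/R_1)g$, where $\chi_0\geq0$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The symbol $\tilde g-b_0^2$ vanishes to second order on $\Gamma$. We define the energy
\[
\mathcal E=\|B_0u_+\|^2+\cQ_{\tilde g-b_0^2}+\text{the same terms for }u_- .
\]
By (b) and \eqref{B0}, the derivative of the first two terms is at most
\[
\cQ_{\fd\tilde g}+C_1\|\chi u\|^2_{H^{n-\frac12}}+\mathrm{Err}.
\]

Near $\Gamma$ we have $-\fd g=2\Lambda\varkappa g_0(\varphi_1^2+\varphi_2^2)$. Let $\chi_1$ be supported in $I$ and equal to $1$ on $I_0$. Let $\chi_2\in C_0^\infty((0,\infty))$ equal $1$ on $[1,2]$. By Lemma~\ref{escape} there are $\psi$, $c_1>0$ and $C_2$, all independent of $R_1$, for which
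\[
-\fd\tilde g+C_2R_1^{-1}r^{-6}\chi_2(r/R_1)^2|\xi|^{2n}-\Lambda c_\psi-c_1\big(|\varphi^+|^2+\chi_1^2(1-\chi)^2\big)|\xi|^{2n}
\]
is nonnegative, and is a positive multiple of $\varphi_1^2+\varphi_2^2$ near $\Gamma$. We apply (c) to this symbol. By G{\aa}rding's inequality, the term with $C_2$ contributes at most
\[
CR_1^{-1}\|\chi_2(r/R_1)U\|_{H^n}^2\lesssim R_1^{-2\alpha}\|u\|_{le}^2
\]
plus a negligible expression, with $C$ independent of $R_1$. We now sum over both signs and use (d) and the choice of $\Lambda$. The result is
\begin{equation}\label{mono}
\frac{d\mathcal E}{dt}+c_2\Big(\sum_\pm\|\Phi_\pm u\|_{H^n}^2+\|\chi u\|^2_{H^{n-\frac12}}+\|(1-\chi)u\|^2_{H^n(I_0)}\Big)\le C_3R_1^{-2\alpha}\|u\|_{le}^2+\mathrm{Err},
\end{equation}
where $c_2>0$ and $C_3$ are independent of $R_1$.

\emph{Step 4. Conclusion.} Apply Lemma~\ref{ends} to $u$ multiplied by two cutoffs. Each equals $1$ on one of the two components of $\{r\notin I_0\}$, and their derivatives are supported in $I_0\setminus\operatorname{supp}\chi$. This bounds the energy and the local energy outside $I_0$ by the data, by $f$, and by the time integral of the bracket in \eqref{mono}. The constant is independent of $R_1$. We integrate \eqref{mono} and fix $R_1$ so large that the first term on its right is absorbed.

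The forms making up $\mathcal E$ have principal symbols $\tilde g\ge0$, positive over $I$. So the sharp G{\aa}rding inequality gives
\[
c\|u\|^2_{H^n(I_0)}-C\|u\|^2_{H^{n-\frac12}(r\le R)}\le\mathcal E\le C\|u\|_{n,\alpha}^2 .
\]
After absorbing the negligible terms we obtain \eqref{highest}, with the extra term $\|u(T)\|^2_{H^{n-1/2}(r\le R)}$ on the right. By interpolation we may replace it by
\[
\|u(T)\|^2_{L^2(r\le R)}\lesssim\|u(0)\|^2_{n,\alpha}+\int_0^T\|u\|_{L^2(r\le R)}\big(\|u\|_{H^1(r\le R)}+\|f\|_{L^2}\big)dt,
\]
where we used the equation. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Duhamel's formula we may take $f=0$. Let $q$ be as in Lemma~\ref{damp}, supported in $r\le R_*$, and let $R$ be as in Proposition~\ref{high}.

We first prove a stationary estimate. Let $\Im\omega>0$ and $|\omega|\le\Omega$. Suppose that $v\in H^{n,\alpha}$, and that $f_0=-(H+i\omega)v$ is in $H^n$ and supported in $r\le R_*$. We claim that
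\begin{equation}\label{res}
\|v\|_{L^2(r\le R)}\le C_\Omega\|f_0\|_{H^n}.
\end{equation}
Apply \eqref{highest} to $e^{-i\omega t}v$ on $[-T,0]$ and let $T\to\infty$. This gives
\[
\|v\|_{le}^2\lesssim\|v\|^2_{L^2(r\le R)}+\|f_0\|_{H^n}^2+\|f_0\|_{H^n}\|v\|_{H^n(r\le R)} .
\]
Since $\tau_\pm\ne0$ on $\Gamma_\pm$, there is a localized operator $B$ of order $-1$ such that \eqref{leprop} applies to $\chi-BH$. Hence $\|v\|_{n,\alpha-\frac12}\le C_\Omega(\|v\|_{le}+\|f_0\|_{H^n})$, and therefore
\[
\|v\|_{n,\alpha-\frac12}\le C_\Omega\big(\|v\|_{L^2(r\le R)}+\|f_0\|_{H^n}\big).
\]
If \eqref{res} failed, there would be $\omega_j\to\omega$ and $v_j$ with $\|v_j\|_{L^2(r\le R)}=1$ and $(H+i\omega_j)v_j\to0$ in $H^n$. The $v_j$ would be bounded in $H^{n,\alpha-\frac12}$. By Rellich's theorem, a weak limit would be a nonzero solution of $Hv=-i\omega v$ in this space, with $\Im\omega\ge0$. This contradicts Proposition~\ref{modes}.

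Let $\eta_0$ be the exponential growth bound of the semigroup on $H^{n,\alpha}$, and let $\eta>\max(\eta_0,0)$. Multiply \eqref{highest} by $2\eta e^{-2\eta T}$ and integrate in $T$. Uniformly in $\eta$ we get
\begin{equation}\label{wt}
\int_0^\infty e^{-2\eta t}\big(\eta\|u\|^2_{n,\alpha}+\|u\|_{le}^2\big)dt\lesssim\|u(0)\|^2_{n,\alpha}+\int_0^\infty e^{-2\eta t}\|u\|^2_{L^2(r\le R)}dt,
\end{equation}
and all terms are finite. We estimate the last one by Plancherel's theorem, using $\hat u(\omega)=\int_0^\infty e^{i\omega t}u\,dt$ on the line $\Im\omega=\eta$.

For $|\omega|\ge\Omega\geq1$ we use $-i\omega\hat u=H\hat u+u(0)$. These frequencies contribute at most
\[
C\Omega^{-2}\int_0^\infty e^{-2\eta t}\|u\|_{le}^2\,dt+C\|u(0)\|^2_{n,\alpha}.
\]
We fix $\Omega$ so that the first term is absorbed in \eqref{wt}.

For $|\omega|\le\Omega$, let $u'$ solve the damped equation of Lemma~\ref{damp} with $u'(0)=u(0)$. Then $-(H+i\omega)(\hat u-\hat u')=q\hat u'$. By \eqref{res},
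\[
\|\hat u\|_{L^2(r\le R)}\lesssim\|\hat u'\|_{n,\alpha-\frac12}.
\]
By Lemma~\ref{damp}, these frequencies contribute at most $C\|u(0)\|_{n,\alpha}^2$.

So the left hand side of \eqref{wt} is at most $C\|u(0)\|^2_{n,\alpha}$, uniformly for $\eta>\max(\eta_0,0)$. Suppose that $\eta_0>0$. Letting $\eta\downarrow\eta_0$, we find that $e^{-\eta_0t}u\in L^2([0,\infty);H^{n,\alpha})$ for all data. Datko's theorem \cite{Da} states that a strongly continuous semigroup on a Hilbert space whose orbits are all square integrable has negative growth bound. This contradicts the definition of $\eta_0$.

Hence $\eta_0\le0$, and letting $\eta\downarrow0$ gives $\|u\|_{LE^{n,\alpha}}\lesssim\|u(0)\|_{n,\alpha}$. Inserting this in \eqref{highest} gives the uniform energy bound.
\end{proof}

The range of weights in the theorem gives a rate of decay, by the argument of \cite{DR2}.

\begin{corr}\label{decay}
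For $n\ge2$ and $\epsilon>0$, the solutions of \eqref{sys} satisfy
\[
\|u(t)\|_{n,0}\lesssim(1+t)^{-3+\epsilon}\|u(0)\|_{n+6,3}.
\]
In particular, $\sup_\Sigma|U(t)|\lesssim(1+t)^{-3+\epsilon}\|u(0)\|_{8,3}$.
\end{corr}

\begin{proof}
Normalize $\|u(0)\|_{n+6,3}=1$, and let $t\ge1$ and $\epsilon<\frac14$. For $j\ge2$ and $0<\alpha<3$, Theorem~\ref{main} gives a time $t'\in[t/2,t]$ with
\begin{equation}\label{pig}
\|u(t')\|_{j-1,\alpha-\frac12}\lesssim t^{-1/2}\|u(t/2)\|_{j,\alpha}.
\end{equation}
If $j\ge3$ and $\alpha>\frac12$, the energy bound allows us to replace $t'$ by $t$. Starting from $j=n+6$ and $\alpha=3-\epsilon$, five such steps give $\|u(t)\|_{n+1,\frac12-\epsilon}\lesssim t^{-5/2}$. One more use of \eqref{pig} gives $\|u(t')\|_{n,-\epsilon}\lesssim t^{-3}$. By H\"older's inequality, $\|u(t')\|_{n,\epsilon}\lesssim t^{-3+2\epsilon}$. The energy bound transfers this to time $t$. The last statement follows by Sobolev embedding.
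\end{proof}

\section{Decay for the components of negative spin}

The remaining radiative quantities are $\Psi_3$, $\Psi_4$ and the shear and acceleration of the ingoing null direction. Suitably normalized, they form a vector $\underline u$ with $\underline u_2=z^4\Psi_4$. It solves the system obtained from \eqref{sys} by reversing the signs of $\pa_t$ and $\pa_\phi$ in Boyer--Lindquist coordinates \cite[(15)]{MYZC}. The variables which are regular at the future event horizon are
\[
\underline U=(\Delta^{-1}\underline u_1,\ \Delta^{-2}\underline u_2,\ \Delta^{-1}\underline u_3,\ \Delta^{-2}\underline u_4).
\]
We deduce their decay from Corollary~\ref{decay}, using an identity of Teukolsky--Starobinsky type \cite{TP}.

\begin{theorem}\label{neg}
Let $Q\ne0$ and $a^2+Q^2<M^2$. For all $n$, $R$ and $\epsilon>0$ there is $n'$ such that every smooth solution $\underline U$ satisfies
\[
\|\underline U(t)\|_{C^n(r_e\le r\le R)}\lesssim(1+t)^{-3+\epsilon}\|r^{n'}\underline U(0)\|_{H^{n'}} .
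\]
\end{theorem}

\begin{proof}
Let $\mathcal Z$ be the class of smooth sections all of whose derivatives are $O((1+t)^{-3+\epsilon})$ for bounded $r$. We use the same notation on the horizon. We show that $\underline U\in\mathcal Z$ when the data are rapidly decreasing. Each step below loses only finitely many derivatives and weights, so this proves the stated inequality. We write $f\equiv0$ if $\Delta^jf\in\mathcal Z$ for some $j$. For smooth $f$, Taylor's formula shows that $f\equiv0$ implies $f\in\mathcal Z$.

\emph{Step 1. A transport estimate.} We claim that
\begin{equation}\label{tr}
f\text{ smooth},\quad Df\equiv0,\quad f|_{r_+}\in\mathcal Z\quad\Longrightarrow\quad f\in\mathcal Z .
\end{equation}
Write $f=f|_{r_+}+\Delta f_1$. Then $(L+\Delta')f_1\in\mathcal Z$. The backward integral curves of $L$ which start in $r\le R$ enter any given neighborhood of $r_+$ within a bounded time, and stay there. Near $r_+$ we have $\Delta'>0$. Integration along these curves gives $f_1=O((1+t)^{-3+\epsilon})$. The field $L$ commutes with $\pa_t$ and with the spherical Laplacian. By \eqref{NL}, $(L+(j+1)\Delta')N^jf_1$ equals, modulo $\mathcal Z$, a sum of terms with fewer $N$ derivatives. The claim follows by induction on $j$.

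\emph{Step 2. Reduction to positive spin.} Apply the change of unknowns of Lemma~\ref{sep} to $\underline u$, and let $(P_1,P_2)$ be the complex conjugate of the result. By \eqref{XY} and \eqref{XYinv}, $(\Delta^{-1}P_1,\Delta^{-2}P_2)$ is related to $\underline U$ by a smooth invertible matrix. Reflection followed by conjugation preserves $\A$ and changes the sign of each $\gamma_j$. So \eqref{FG} becomes
\[
(D-\gamma_0)P_2=(A_1-2h)P_1,\qquad(\Delta D-\Delta'+E)P_1=(A_2+2h)P_2 .
\]
Applying $D^j$ we get
\begin{equation}\label{aj}
(D-\gamma_0)D^jP_2=(A_1-2h)D^jP_1+j\gamma_1D^{j-1}P_1,
\end{equation}
\begin{multline}\label{bj}
(\Delta D+(j-1)\Delta'+E)D^jP_1+j(j-3+2\gamma_2\varrho)D^{j-1}P_1+j(j-1)\gamma_2D^{j-2}P_1\\
=(A_2+2h)D^jP_2-j\gamma_1D^{j-1}P_2 .
\end{multline}
Define
\[
R_1=D^3P_2+2hD^2P_1,\qquad R_2=D^3P_1 .
\]
By \eqref{gam}, equation \eqref{aj} with $j=3$ is the first equation in \eqref{RR}. For $j=3$ the right hand side of \eqref{bj} is $A_2D^3P_2+2h(D-\gamma_0)D^2P_2$. By \eqref{aj} with $j=2$, this equals
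\[
A_2R_1+6\gamma_2\varrho D^2P_1+6\gamma_2DP_1 .
\]
So the second equation in \eqref{RR} holds as well.

Since $D$ maps $\Delta^jC^\infty$ to $\Delta^{j-1}C^\infty$, the pair $(\Delta R_1,\Delta^2R_2)$ is a smooth solution of \eqref{FG}. Its data are obtained from those of $\underline U$ by a differential operator with polynomially bounded coefficients. Corollary~\ref{decay} gives
\begin{equation}\label{R0}
D^3P_1\equiv0,\qquad D^3P_2+2hD^2P_1\equiv0 .
\end{equation}
Combined with \eqref{aj} for $j=2$, this yields
\begin{equation}\label{star}
A_1D^2P_1+\gamma_0D^2P_2+2\gamma_1DP_1\equiv0 .
\end{equation}

\emph{Step 3. The traces on the horizon.} In this step coefficients acting on traces are evaluated at $r_+$. Let $q_0$ be the trace of $\Delta D^2P_1$. From \eqref{R0} and \eqref{star} we obtain
\[
(2Z-\Delta')q_0\in\mathcal Z,\qquad A_1q_0\in\mathcal Z .
\]
We use the first relation to eliminate $\pa_t$ from the second. Then $A_1$ becomes an operator on $\Sp^2$.

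This operator is elliptic. Its principal symbol is the Hermitian symbol of $\A$ plus the imaginary scalar symbol of $\gamma_1\varrho$. Since $\varrho>0$ at $r_+$, the latter vanishes only when $\xi_t=0$, and then the former is the invertible symbol of $\A_0$. The operator is also injective. Indeed, on each azimuthal mode the relation $2Z=\Delta'$ means that $\beta=-1$, so \eqref{nonzero} applies. Elliptic estimates on $\Sp^2$, applied to $q_0$ and its time derivatives, give $q_0\in\mathcal Z$.

Now write $D^2P_1=\Delta^{-1}q_0+f$ with $f$ smooth. Then $D^2P_1\equiv f$ and $Df\equiv0$. Let $q_1,q_2,q_3$ be the traces of $DP_1$, $f$ and $D^2P_2$. We have $2Zq_1=q_0\in\mathcal Z$ and $Zq_2\in\mathcal Z$. The traces of $P_1$ and $DP_2$ vanish, and $E=-2Z$ on the horizon. So \eqref{aj} with $j=1$, \eqref{star}, and \eqref{bj} with $j=2$ give
\[
q_3=(A_1-2h)q_1,\qquad A_1q_2+\gamma_0q_3+2\gamma_1q_1\in\mathcal Z,
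\]
\[
\Delta'q_2+(4\gamma_2\varrho-2)q_1-(A_2+2h)q_3\in\mathcal Z .
\]
Eliminating $q_3$ with the help of \eqref{gam}, we find
\[
A_1q_2+(\gamma_0A_1-\gamma_1)q_1\in\mathcal Z,\qquad\Delta'q_2-(A_1A_2+2+2\gamma_2\varrho)q_1\in\mathcal Z .
\]
Hence $\mathbb Tq_1\in\mathcal Z$, with $\mathbb T$ as in \eqref{T}.

Eliminate $\pa_t$ using $Zq_1\in\mathcal Z$. Then $\mathbb T$ becomes a third order operator on $\Sp^2$ with the principal symbol of $A_1^2A_2$, and it is elliptic as before. On each azimuthal mode we now have $\beta=0$ and $\omega$ real, so $\mathbb T$ is a polynomial in the selfadjoint operator $\A$. It is injective by \eqref{nonzero}. Therefore $q_1\in\mathcal Z$, and then $q_2,q_3\in\mathcal Z$.

Finally we apply \eqref{tr} in turn to $f$, $DP_1$ and $P_1$. Using \eqref{R0}, we then apply it to $D^2P_2$, $DP_2$ and $P_2$. We obtain $P_1,P_2\in\mathcal Z$, and so $\underline U\in\mathcal Z$.
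\end{proof}

\end{document}
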